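\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\title[Langevin dynamics from anharmonic reservoirs]{A derivation of the Langevin equation from anharmonic Hamiltonian reservoirs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study heavy particles in $\RR^d$, $d\ge2$, tied to long anharmonic chains with a rotation invariant interaction of finite range. The dynamics is Hamiltonian and the anharmonicity is fixed. In the limit of large mass we prove that the particles obey the Langevin equation, with an explicit friction coefficient. Neither ergodicity nor integrability of the chains is assumed. When the Hessian of the potential is bounded above, we also obtain the limit of the trajectory of an adiabatic piston, that is, of a particle tied to chains at different temperatures.
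\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The usual description of a particle in contact with a heat bath at temperature $T$ is the Langevin equation
\[
m\,dX=Y\,dt,\qquad dY=-\nabla U(X)\,dt-\frac{\gamma}{m}\,Y\,dt+\sqrt{2\gamma T}\,d\cB,
\]
where $\cB$ is a Brownian motion and $\gamma$ is the friction. An old problem of statistical mechanics is to derive this equation, and the value of $\gamma$, from Newton's law for the particle and the bath, with randomness only in the initial data. The rigorous results concern mainly three kinds of baths:
\begin{itemize}
\item harmonic lattices and linear wave fields, which can be integrated out exactly \cite{Rub,MB,FKM}; these also serve as reservoirs in the theory of open systems \cite{JP,EPR};
\item ideal gases, whose atoms interact only with the distinguished particle \cite{Hol,DGL,BLB}, as in the work on the massive and the adiabatic piston \cite{CLS,GP};
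\item hard discs in the Boltzmann--Grad limit, where the volume fraction tends to zero \cite{BGS}.
\end{itemize}
Diffusion limits are also known for a heavy disc hit by a single particle in a dispersing billiard \cite{CD}, and for a tagged particle of the integrable Toda lattice \cite{AN}.

For an extended non-integrable bath at fixed interaction strength we know of no derivation. Numerically, a heavy impurity in a Fermi--Pasta--Ulam (FPU) chain does show an exponential relaxation of its momentum \cite{RB}. The expected reason is that the impurity emits and absorbs long sound waves. A proof along these lines needs a Boltzmann--Gibbs principle, which replaces the microscopic stress by a linear function of the conserved fields \cite{Spo}. For anharmonic chains this principle has been proved after adding a conservative noise \cite{OX}. Without noise, the general theory gives a projection onto an abstract space of conserved quantities \cite{Doy}, and identifying that space is an open ergodic problem.

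In this paper we derive the Langevin equation when the bath consists of anharmonic chains whose atoms move in $\RR^d$, $d\ge2$, with a Euclidean invariant interaction and with no applied tension. These are ideal polymers in a vacuum. Simulations of such polymers show weakly damped waves in spite of a strong nonlinearity \cite{Deu}. Our class contains the vector FPU chain with potential $|r|^2/2+|r|^4/4$, non-convex potentials, and bending interactions. Each chain contributes the friction $\sqrt{T/\chi}$, where $\chi$ is its mean square extension per bond and per coordinate. The first theorem covers a finite system of interacting heavy particles, each with its own temperature. The second allows one particle to touch reservoirs at different temperatures.

The proof does not identify the conserved quantities of the chain. It uses the balance of torques to construct a polynomial whose time derivative is close to the nonlinear part of the stress. For the piston there is a further difficulty. Heat flows through the particle, and we can only bound the resulting entropy by a multiple of $\log N$, where $N$ is the order of the mass. We compensate for this with a Boltzmann--Gibbs principle whose error has variance $o(1/\log N)$.

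Several of our tools are borrowed. Writing a current as a gradient, plus a term in the range of the generator, plus a small remainder, is Varadhan's approach to non-gradient systems \cite[Chapter 7]{KL}. The bilocal expression that we differentiate is of the kind behind the div--curl lemma \cite{Tar} and the factorization of \cite{Zam}. Logarithmic cutoffs are familiar from the Mermin--Wagner theorem \cite{Pfi}. Test functions moving at the characteristic velocity are standard for fluctuation fields, see for instance \cite{ABGS} for a chain with noise.

\subsection*{Outline of the paper}
Section \ref{sec:model} describes the mechanical system and Section \ref{sec:results} states the two theorems. In Section \ref{sec:proof} we deduce them from three estimates. These are a Boltzmann--Gibbs principle (Section \ref{sec:BG}), a bound on the heat exchanged (Section \ref{sec:heat}), and the tightness of the momenta (Section \ref{sec:tight}).

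\subsection*{Notations}
Numerical superscripts on vectors denote coordinates, and $v\wedge v'=v^1v'^2-v^2v'^1$. Constants $C$ may change from line to line and never depend on $N$. A subscript, as in $C_q$, stresses the dependence on a parameter. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$.

\section{The model}\label{sec:model}

\subsection{The reservoirs}
Fix $d\ge2$ and $R\ge1$. A chain has $L$ atoms of unit mass, with positions $q_x\in\RR^d$ and momenta $p_x\in\RR^d$, $1\le x\le L$. It is tied to a heavy particle located at $q_0$, and its other end is free. In terms of the bonds $r_x=q_x-q_{x-1}$, its energy and its stress are
\[
H=\sum_{x=1}^L\Big(\frac{|p_x|^2}{2}+V(r_x)\Big)+\sum_{x=1}^{L-R}W(r_x,\dots,r_{x+R}),\qquad F_x=\nabla_{r_x}H .
\]
We always assume the following.
\begin{itemize}
\item[(H1)] $V$ and $W$ are of class $C^2$. We have $V(r)\ge |r|/C-C$ and $|\nabla V(r)|\le C(1+|r|)^C$. The function $W$ and its derivatives of order one and two are bounded.
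\item[(H2)] $V$ and $W$ are unchanged when the same element of $O(d)$ is applied to all their arguments.
\end{itemize}
For Theorem \ref{thm:piston} only, we also assume:
\begin{itemize}
\item[(H3)] $\nabla^2V\le C\,\mathrm{Id}$.
\end{itemize}

Let $\mu_T^L$ be the probability measure proportional to $e^{-H/T}\,dr\,dp$. We recall some standard facts on one-dimensional Gibbs measures \cite{Geo}.

\begin{lemma}\label{lem:gibbs}
The chain indexed by $\ZZ$ has a unique Gibbs measure $\mu_T$. It is invariant under the shifts $\tau_x$ and under $O(d)$. If the event $E$ depends on the sites $x\le0$ and $E'$ on the sites $x\ge\ell\ge1$, then
\begin{equation}\label{eq:mixing}
|\mu_T(E\cap E')-\mu_T(E)\mu_T(E')|\le Ce^{-\ell/C}\mu_T(E)\mu_T(E').
\end{equation}
Moreover $\mu_T^L\le C\mu_T$ on the sites $1,\dots,L$, and the marginals of these two measures on $[\ell,L-\ell]$ are within $Ce^{-\ell/C}$ in total variation.
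\end{lemma}

\begin{proof}
Take $e^{-(|p|^2/2+V(r))/T}dr\,dp$ as a priori measure and group the sites in blocks of length $R$. Only adjacent blocks interact, and the transfer kernel lies between two positive constants. Uniqueness and \eqref{eq:mixing} follow from the Perron--Frobenius theorem and Doeblin's condition. The invariances follow from uniqueness. Let $T\log Z_y$ be the sum of the terms $W$ that contain both $r_y$ and $r_{y+1}$. Then $\mu_T^L(f)=\mu_T(fZ_0Z_L)/\mu_T(Z_0Z_L)$, and $\log Z_y$ is bounded. With \eqref{eq:mixing}, this gives the last two claims.
\end{proof}

We write $\langle\cdot\rangle$ for the average under $\mu_T$. A \emph{local function} is a function of finitely many sites with finite moments of all orders. By \eqref{eq:mixing}, a joint cumulant of translates of local functions decays exponentially in the largest gap between their positions. For local functions we set
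\[
(f,f')_{\cH}=\sum_{x\in\ZZ}\big(\langle f\,\tau_xf'\rangle-\langle f\rangle\langle f'\rangle\big),\qquad \|f\|_{\cH}^2=(f,f)_{\cH}.
\]
Define
\begin{equation}\label{eq:c}
\chi(T)=\|r_0^1\|_{\cH}^2=\lim_{\ell\to\infty}\frac{\langle|r_1+\dots+r_\ell|^2\rangle}{d\,\ell},\qquad c(T)=\sqrt{\frac{T}{\chi(T)}}.
\end{equation}
Integration by parts gives $(F_0^j,r_0^j)_{\cH}=T$, so $\chi>0$. The nonlinear part of the stress is
\[
w_x=F_x-c^2r_x,\qquad\text{and it satisfies}\qquad (w_0^j,r_0^j)_{\cH}=0 .
\]

\subsection{The coupled dynamics}
There are $n$ heavy particles, with positions $Q_i\in\RR^d$, momenta $P_i$ and masses $m_iN$, where $m_i>0$ is fixed and $N\to\infty$. Their potential energy is $U(Q/\sqrt N)$, where $U\in C^2(\RR^{nd})$ is bounded below. The chains are indexed by a finite set $\cA=\cA_1\sqcup\dots\sqcup\cA_n$, and those in $\cA_i$ are tied to particle $i$. The set $\cA_i$ may be empty. The length $L=L_N$ satisfies $L_N/N\to\infty$. For $\alpha\in\cA_i$ and $1\le x\le L$, the equations of motion are
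\begin{equation}\label{eq:motion}
\begin{aligned}
\dot Q_i&=\frac{P_i}{m_iN}, &\qquad \dot P_i&=-\frac1{\sqrt N}(\nabla_iU)\Big(\frac{Q}{\sqrt N}\Big)+\sum_{\beta\in\cA_i}F_1^\beta,\\
\dot r_x^\alpha&=p_x^\alpha-p_{x-1}^\alpha, & \dot p_x^\alpha&=F_{x+1}^\alpha-F_x^\alpha,
\end{aligned}
\end{equation}
with $p_0^\alpha=\dot Q_i$ and $F_{L+1}^\alpha=0$. The flow preserves the total energy, so it is global. It also preserves Lebesgue measure. The case $n=1$, $|\cA|=2$ is an anharmonic version of Rubin's model of a heavy impurity \cite{Rub}.

For one chain and any numbers $(a_x)_{x\ge0}$ that vanish for $x\ge L$, summation by parts gives
\begin{equation}\label{eq:parts}
\begin{gathered}
\sum_{x\ge1}a_x\dot p_x=-a_0F_1-\sum_{x\ge1}(a_x-a_{x-1})F_x,\\
\sum_{x\ge1}a_x\dot r_x=-a_1p_0-\sum_{x\ge1}(a_{x+1}-a_x)p_x,\qquad \dot H=-p_0\cdot F_1 .
\end{gathered}
\end{equation}
A dot always refers to the microscopic time of \eqref{eq:motion}, while $f(t)$ denotes the value of an observable $f$ at the microscopic time $Nt$. The rescaled variables are
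\[
X^N(t)=Q(t)/\sqrt N,\qquad Y^N(t)=P(t)/\sqrt N .
\]
At time zero, the chains and $(X^N,Y^N)$ are independent. Chain $\alpha$ has law $\mu^L_{T_\alpha}$ for some $T_\alpha>0$, and $(X^N(0),Y^N(0))$ has a fixed density $\pi_0$ on $\RR^{2nd}$. We denote by $\PP$ this initial law and by $\EE$ its expectation.

\section{Statement of results}\label{sec:results}

Put $c_\alpha=c(T_\alpha)$ and $\gamma_i=\sum_{\alpha\in\cA_i}c_\alpha$. The limiting equation is
\begin{equation}\label{eq:langevin}
m_i\,dX_i=Y_i\,dt,\qquad dY_i=-\nabla_iU(X)\,dt-\frac{\gamma_i}{m_i}Y_i\,dt+\sum_{\alpha\in\cA_i}\sqrt{2c_\alpha T_\alpha}\,d\cB_\alpha .
\end{equation}
The $\cB_\alpha$ are independent standard Brownian motions in $\RR^d$, and the initial condition is independent of them and has density $\pi_0$. The solution does not explode, since the generator applied to the energy is bounded above. We fix a time horizon $t_*>0$.

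\begin{theorem}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}, and that chains tied to the same particle have the same temperature. Then $(X^N,Y^N)$ converges in law in $C([0,t_*],\RR^{2nd})$ to the solution $(X,Y)$ of \eqref{eq:langevin}.
\end{theorem}

Different particles may have different temperatures. The theorem thus produces, for example, a finite oscillator chain driven by two Langevin thermostats at its ends. The next result removes the condition on the temperatures.

\begin{theorem}\label{thm:piston}
Assume \textup{(H1)}, \textup{(H2)} and \textup{(H3)}, and let the temperatures $T_\alpha$ be arbitrary. Then $X^N$ converges in law in $C([0,t_*],\RR^{nd})$ to the position process $X$ of \eqref{eq:langevin}.
\end{theorem}

For a free piston between two chains, the limit is an integrated Ornstein--Uhlenbeck process with friction $c_1+c_2$ and temperature $(c_1T_1+c_2T_2)/(c_1+c_2)$. Condition (H3) allows any bounded Hessian, as for $V(r)=|r|^2/2+a\cos|r|$ with $a\in\RR$ arbitrary.

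\begin{remark}
The noise is an explicit function of the initial data. In both theorems the convergence holds jointly with that of
\begin{equation}\label{eq:BN}
\cB^N_\alpha(t)=\frac1{\sqrt{2c_\alpha T_\alpha N}}\int_0^{c_\alpha Nt}\big(p^\alpha_{\lceil v\rceil}(0)+c_\alpha r^\alpha_{\lceil v\rceil}(0)\big)\,dv
\end{equation}
to $\cB_\alpha$. This is the part of the initial sound wave that has reached the particle by time $t$.
\end{remark}

\begin{remark}
The assumption $d\ge2$ is essential to the proof, and the problem remains open for scalar FPU chains. In Theorem \ref{thm:piston} we do not prove uniform convergence of $Y^N$. It converges as a distribution in time, being proportional to the derivative of $X^N$.
\end{remark}

\section{Proof of the main theorems}\label{sec:proof}

By approximation in total variation we may assume that $\pi_0$ is bounded and has compact support. We fix $\Lambda$ so large that this support lies in $\{|X|+|Y|<\Lambda\}$, and we let $\Lambda\to\infty$ at the very end. Constants may depend on $\Lambda$. We often drop the superscript $N$.

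\subsection{Comparison with a product measure}
Let $\nu$ be the product measure under which $X$ is uniform on $\{|X|\le\Lambda\}$, $Y$ is a standard Gaussian vector, and chain $\alpha$ has law $\mu^L_{T_\alpha}$. Set
\[
S(t)=\sum_{\alpha}\frac{H_\alpha(t)-H_\alpha(0)}{T_\alpha}+\frac{|Y(t)|^2}2,
\]
and, for $A\ge1$,
\begin{gather*}
\theta=t_*\wedge\inf\{t:|X(t)|\ge\Lambda\},\qquad \sigma=t_*\wedge\inf\{t:|X(t)|+|Y(t)|\ge\Lambda\},\\
\zeta_A=\inf\{t:S(t)\ge A\log N\}.
\end{gather*}

\begin{lemma}\label{lem:compare}
For every $t$, every $u$ and every observable $\Phi\ge0$,
\[
\EE\big[\Phi(t)\,\one\{t\le\theta,\ S(t)\le u\}\big]\le Ce^{u}\,\nu(\Phi).
\]
\end{lemma}

\begin{proof}
On $\{t\le\theta\}$, the density of $\PP$ at the initial point is at most $Ce^{S(t)}$ times the density of $\nu$ at the point reached at time $t$. The claim follows because the flow preserves Lebesgue measure.
\end{proof}

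By \eqref{eq:motion} and \eqref{eq:parts}, the derivative in $t$ of $|Y_i|^2/(2m_i)+\sum_{\alpha\in\cA_i}H_\alpha$ is $-\nabla_iU(X)\cdot Y_i/m_i$. Hence, under the assumptions of Theorem \ref{thm:main},
\begin{equation}\label{eq:Sbounded}
S(t)\le C\qquad\text{for all }t\le\sigma .
\end{equation}

\subsection{The force exerted by a chain}
For $\alpha\in\cA_i$ we define the remainder $\rho_\alpha$ by
\begin{multline}\label{eq:rho}
\sqrt N\int_0^t(t-s)F_1^\alpha(s)\,ds=-c_\alpha\int_0^t\big(X_i(s)-X_i(0)\big)ds\\
+\sqrt{2c_\alpha T_\alpha}\int_0^t\cB_\alpha^N(s)\,ds+\rho_\alpha(t).
\end{multline}
In the next lemma we omit $\alpha$ and $i$. We put $J=\lceil cNt_*\rceil+1$ and
\[
\Theta=|p_0|+\max_{1\le x\le J}\big(|p_x|+|r_x|+|F_x|\big).
\]

\begin{lemma}\label{lem:force}
For $N$ large and $t\le t_*$,
\[
|\rho(t)|\le\frac1{c\sqrt N}\bigg|\int_0^t\sum_{1\le x<cN(t-s)}w_x(s)\,ds\bigg|+\frac{C}{\sqrt N}\Big(\Theta(0)+\int_0^t\Theta(s)\,ds\Big).
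\]
\end{lemma}

\begin{proof}
Let $a_x(s)=(t-s-x/(cN))_+$ and $y=cN(t-s)$. For almost every $s$ we have $\partial_sa_x=-\one\{x<y\}$. Each of $cN(a_{x-1}-a_x)$ and $cN(a_x-a_{x+1})$ lies in $[0,1]$ and equals $\one\{x<y\}$ for all but at most one $x$. Also $a_0=t-s$ and $cN|a_1-a_0|\le1$. So \eqref{eq:parts} gives
\[
\frac{d}{ds}\sum_{x\ge1}a_x(p_x+cr_x)=-N(t-s)(F_1+cp_0)+\frac1c\sum_{1\le x<y}w_x+O(\Theta).
\]
Divide by $\sqrt N$ and integrate over $s\in[0,t]$. Since $\sqrt Np_0=dX/ds$, the term with $p_0$ gives $-c\int_0^t(X(s)-X(0))ds$. At $s=t$ all the $a_x$ vanish. At $s=0$,
\[
\frac1{\sqrt N}\sum_{x\ge1}a_x(0)(p_x+cr_x)(0)=\frac1{\sqrt N}\int_0^t\sum_{1\le x\le cNs}(p_x+cr_x)(0)\,ds,
\]
which is $\sqrt{2cT}\int_0^t\cB^N(s)ds+O(\Theta(0)/\sqrt N)$.
\end{proof}

\subsection{Three estimates}
The following statements are proved in Sections \ref{sec:BG}, \ref{sec:heat} and \ref{sec:tight} respectively.

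\begin{proposition}\label{prop:BG}
For arbitrary temperatures, every $A\ge1$ and every $\alpha$, the variable $\sup_{t\le\theta\wedge\zeta_A}|\rho_\alpha(t)|$ tends to zero in probability.
\end{proposition}

\begin{proposition}\label{prop:heat}
Under \textup{(H3)}, there is $A$ such that $\zeta_A>\theta$ with high probability.
\end{proposition}

\begin{proposition}\label{prop:tight}
Under the assumptions of Theorem \ref{thm:main}, for $N$ large and all $h>0$,
\[
\EE\Big[\sup_{s,t\le\sigma,\ |t-s|\le h}|Y^N(t)-Y^N(s)|\Big]\le Ch^{1/4}.
\]
\end{proposition}

\subsection{Identification of the limit}
Under $\mu_T$ the sequence $p_x+cr_x$ is stationary and centered, with asymptotic covariance $(T+c^2\chi)\mathrm{Id}=2T\,\mathrm{Id}$. Donsker's theorem holds for square integrable stationary sequences with exponential $\varphi$-mixing \cite[Theorem 20.1]{Bil}, so it applies by \eqref{eq:mixing}. The first $N^{1/4}$ terms of \eqref{eq:BN} are negligible, and Lemma \ref{lem:gibbs} then transfers the result to $\mu_T^L$. Therefore $(\cB^N_\alpha)_\alpha$ converges in law to $(\cB_\alpha)_\alpha$, independently of $(X^N(0),Y^N(0))$.

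Let $\widetilde U$ be a compactly supported $C^2$ function equal to $U$ on $\{|X|\le\Lambda\}$. Define $(\widetilde X,\widetilde Y)$ by $\widetilde X(0)=X^N(0)$, $m_i\,d\widetilde X_i=\widetilde Y_i\,dt$ and
\[
\widetilde Y_i(t)=Y_i^N(0)-\int_0^t\nabla_i\widetilde U(\widetilde X)\,ds-\gamma_i\big(\widetilde X_i(t)-\widetilde X_i(0)\big)+\sum_{\alpha\in\cA_i}\sqrt{2c_\alpha T_\alpha}\,\cB^N_\alpha(t).
\]
The solution is a Lipschitz function of the initial condition and of the paths $\cB_\alpha^N$ in the uniform norm. So $(\widetilde X,\widetilde Y)$ converges in law to the solution of \eqref{eq:langevin} with $\widetilde U$ in place of $U$.

On the other hand, \eqref{eq:motion} gives
\[
m_i\big(X_i^N(t)-X_i^N(0)\big)=tY^N_i(0)+\int_0^t(t-s)\Big(-\nabla_iU(X^N)+\sqrt N\sum_{\alpha\in\cA_i}F_1^\alpha\Big)ds .
\]
Insert \eqref{eq:rho}. Up to time $\theta$, the process $X^N$ then solves the same integral equation as $\widetilde X$, apart from the terms $\rho_\alpha$. By Gronwall's lemma,
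\begin{equation}\label{eq:gronwall}
\sup_{s\le t}|X^N(s)-\widetilde X(s)|\le C\max_\alpha\sup_{s\le t}|\rho_\alpha(s)|,\qquad t\le\theta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:piston}]
By \eqref{eq:gronwall} and Propositions \ref{prop:BG} and \ref{prop:heat}, $X^N-\widetilde X$ tends to zero in probability, uniformly on $[0,\theta]$. If this difference is less than $1$ and $\sup_{t\le t_*}|\widetilde X|<\Lambda-1$, then $\theta=t_*$. The limiting equations with $U$ and with $\widetilde U$ have the same solution until $|X|$ reaches $\Lambda$. Hence the upper limit of $\PP(\sup|\widetilde X|\ge\Lambda-1)$ is at most the probability that the solution of \eqref{eq:langevin} reaches $|X|\ge\Lambda-1$ by time $t_*$. This probability vanishes as $\Lambda\to\infty$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Sbounded}, $\sigma\le\theta\wedge\zeta_1$ for large $N$. So $X^N-\widetilde X$ tends to zero in probability, uniformly on $[0,\sigma]$. Let $\omega$ be the modulus of continuity of $Y^N-\widetilde Y$ on $[0,\sigma]$. This difference vanishes at time zero, and its integral has components $m_i(X_i^N-\widetilde X_i)$. Thus, for every $h>0$,
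\[
\sup_{t\le\sigma}|Y^N-\widetilde Y|\le\omega(h)+Ch^{-1}\sup_{t\le\sigma}|X^N-\widetilde X| .
\]
Proposition \ref{prop:tight} and the tightness of $\widetilde Y$ show that the left side tends to zero in probability. We remove the stopping time as in the previous proof.
\end{proof}

\section{The Boltzmann--Gibbs principle}\label{sec:BG}

Until Section \ref{sec:proofBG} we work with the infinite chain under $\mu_T$, and all statements are static. On polynomials in $(r,p)$, let $\cL$ be the derivation defined by $\cL r_x=p_x-p_{x-1}$ and $\cL p_x=F_{x+1}-F_x$. For local functions we write $f\simeq f'$ if
\[
f-f'=\cL g+\tau_1h-h
\]
for a polynomial $g$ and a local function $h$. In particular $\tau_xf\simeq f$. Integration by parts gives $\langle\cL g\rangle=0$ for every polynomial $g$. Hence $\sum_x\langle r_x\,\cL g\rangle=-\sum_x\langle(p_x-p_{x-1})\,g\rangle=0$, and
\begin{equation}\label{eq:orth}
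f\simeq0\quad\Longrightarrow\quad(f,r_0^j)_{\cH}=0 .
\end{equation}
Our goal is to show that $w_0^j$ is equivalent to a function with a very small norm.

\subsection{Cubic forms}
For a finitely supported $a:\ZZ^2\to\RR$, let $D_1a$, $D_2a$, $D_3a$ be its forward differences in the directions $(1,0)$, $(0,1)$, $(1,1)$. By a \emph{line} we mean a line of $\ZZ^2$ in one of these three directions. Let $|a|_2$ be the $\ell^2$ norm of $a$, and $|a|_*$ the largest $\ell^2$ norm of its restriction to a line.

Let $f,f',f''$ be real local functions which are odd under $(r,p)\mapsto(-r,-p)$, and write $f_x=\tau_xf$. The Wick product is obtained by subtracting the three \emph{contractions}:
\[
{:}f_xf'_0f''_z{:}\;=f_xf'_0f''_z-\langle f_xf'_0\rangle f''_z-\langle f_xf''_z\rangle f'_0-\langle f'_0f''_z\rangle f_x .
\]

\begin{lemma}\label{lem:cubic}
We have
\[
\Big\|\sum_{x,z}a(x,z)\,{:}f_xf'_0f''_z{:}\Big\|_{\cH}^2\le C_{f,f''}\|f'\|_{\cH}^2\,|a|_2^2+C_{f,f',f''}\big(|D_3a|_2^2+|a|_*^2\big).
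\]
In particular the left side is at most $C_{f,f',f''}|a|_2^2$.
\end{lemma}

\begin{proof}
Expand the covariance of two Wick products in joint cumulants of the six factors. Cumulants of odd order vanish. The contractions cancel exactly the partitions in which a block is a pair inside one of the two triples.

Consider first a partition with a block of size four or six. Fix the relative positions inside each block. This confines the argument of each of the two kernels to a line, and one argument determines the other. By the Cauchy--Schwarz inequality the remaining sum is at most $|a|_*^2$. Since the cumulants are summable, these partitions contribute at most $C_{f,f',f''}|a|_*^2$.

There remain the six pairings of one triple with the other. Let $S_f(\xi)=\sum_xe^{ix\xi}\langle f_0f_x\rangle$. The cross-spectral density of $f$ and $f'$ is bounded by $(S_fS_{f'})^{1/2}$. So, by Fourier transformation and the Cauchy--Schwarz inequality, each pairing contributes at most
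\[
\frac1{(2\pi)^2}\int_{[-\pi,\pi]^2}|\hat a(\xi,\xi')|^2\,S_f(\xi)\,S_{f'}(\xi+\xi')\,S_{f''}(\xi')\,d\xi\,d\xi' .
\]
The spectral densities are smooth and even, so $S_{f'}(\xi)\le\|f'\|^2_{\cH}+C_{f'}|e^{i\xi}-1|^2$. Parseval's identity gives the claim.
\end{proof}

\subsection{Decomposition of the stress}
We first record the balance of torques. Let $t_x^j=r_{x+j}\wedge\nabla_{r_{x+j}}W(r_x,\dots,r_{x+R})$ for $0\le j\le R$. Invariance under rotations of the first two coordinates gives $r\wedge\nabla V(r)=0$ and $\sum_jt^j_x=0$. Therefore
\begin{equation}\label{eq:torque}
r_x\wedge F_x=\sum_{j=0}^Rt^j_{x-j}=M_x-M_{x+1},\qquad M_x=\sum_{j=1}^R\sum_{l=1}^jt^j_{x-l}.
\end{equation}
We say that a function is of \emph{type $j$} if it changes sign under the reflection of the $j$-th coordinate axis and is invariant under the reflections of the other axes.

The next lemma turns any decomposition of $w$ into a better one.

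\begin{lemma}\label{lem:step}
There is a constant $C_1$, depending only on the chain and on $T$, with the following property. Let $\lambda\in(0,1]$, and suppose that
\[
w_0^j=\cL g^j+\tau_1h^j-h^j+e^j,\qquad\|e^j\|_{\cH}\le\delta,\qquad j=1,2,
\]
where $g^j$ is a polynomial, $h^j$ and $e^j$ are local, and all three are of type $j$. Then for each $j\le d$ and all large $K$ there is a decomposition of the same kind,
\begin{equation}\label{eq:decomp}
w_0^j=\cL g_K+\tau_1h_K-h_K+e_K,
\end{equation}
such that:
\begin{itemize}
\item[(a)] $g_K$, $\cL g_K$, $h_K$, $e_K$ depend on the sites in $[-CK,CK]$ and have $L^q$ norms at most $C_qK^3$ for every $q<\infty$, with constants independent of $K$;
\item[(b)] $\limsup_{K\to\infty}\|e_K\|_{\cH}^2\log K\le C_1(\lambda+\delta^2/\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry we take $j=2$. In this proof the constants $C$ do not depend on $\lambda$ or on the given decomposition, whereas those implicit in $O(\cdot)$ may.

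\smallskip
\emph{Step 1: the kernels.} Fix a smooth $\phi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
\[
\kappa(x,z)=\phi\Big(\frac{\log(x^2+\lambda^2z^2)}{\log K}\Big),\qquad
k(x,z)=\begin{cases}\kappa(x-\frac12,z),&x\le0,\\-\kappa(x-\frac12,z),&x\ge1,\end{cases}
\]
with $\kappa(0,0)=1$. Define on $\ZZ^2$
\begin{gather*}
a(x,z)=\one\{x\ne0\}D_1k(x,z)=\kappa(|x|-\tfrac12,z)-\kappa(|x|+\tfrac12,z),\\
b(x,z)=D_2k(x+1,z),\qquad\tilde a(x,z)=\tfrac12\big(a(x,z)-a(x,z-x)\big).
\end{gather*}
The kernel $a$ is even in $x$, and
\begin{equation}\label{eq:D3}
D_3k(x,z)=a(x,z)+b(x,z)-2\,\one\{x=0\}\,\kappa(\tfrac12,z).
\end{equation}
Let $\varrho=(x^2+\lambda^2z^2)^{1/2}$. For $1\le i+l\le2$, the derivative $\partial_x^i\partial_z^l\kappa$ is supported in $\sqrt K\le\varrho\le K$ and is bounded by $C\lambda^l\varrho^{-i-l}/\log K$. For $s\ge1$ the set $\{\varrho\le s\}$ contains at most $Cs^2/\lambda$ lattice points, and at most $Cs/\lambda$ points of any line. Moreover $|\tilde a|_2^2\le\sum_{x,z}x^2|D_2a(x,z)|^2$. Summing over dyadic ranges of $\varrho$, we obtain
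\begin{equation}\label{eq:kernels}
|a|_2^2\le\frac C{\lambda\log K},\qquad|b|_2^2+|D_2k|_2^2+|\tilde a|_2^2\le\frac{C\lambda}{\log K},
\end{equation}
and, for $i=1,2,3$,
\begin{equation}\label{eq:second}
|a|_*^2+|D_ia|_2^2+\sup_{\text{lines }\Delta}\ \sum_{(x,z)\in\Delta}|D_ia(x,z)|=O(K^{-1/2}).
\end{equation}

\smallskip
\emph{Step 2: an identity.} For vector valued local functions whose coordinates $1$ and $2$ are of type $1$ and $2$, put
\[
[f,f',f'']_a=\sum_{x,z}a(x,z)\,(f_x\wedge f'_0)\,(f''_z)^1 .
\]
This function is of type $2$. We apply $\cL$ to $[r,p,r]_k$, sum by parts in $x$ and $z$, and shift by one site the terms containing $F_1$. The result is
\[
0\simeq[r,F,r]_{D_3k}-[p,p,r]_{D_1k}-[r,p,p]_{D_2k}.
\]
The kernel $k$ jumps between $x=0$ and $x=1$, but the jump contributes almost nothing. In the second bracket it is multiplied by $p_0\wedge p_0=0$. In the first, by \eqref{eq:D3} and \eqref{eq:torque}, it gives
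\[
-2\sum_z\kappa(\tfrac12,z)(M_0-M_1)\,r_z^1\ \simeq\ 2\sum_z\big(\kappa(\tfrac12,z+1)-\kappa(\tfrac12,z)\big)M_0\,r_z^1=:\mathcal M .
\]
By reflection symmetry $\langle M_0\rangle=\langle M_0r_z^1\rangle=0$. The cumulant expansion then gives $|(M_0r_z^1,M_0r_{z'}^1)_{\cH}|\le Ce^{-|z-z'|/C}$. Hence $\|\mathcal M\|_{\cH}^2=O(K^{-1/2})$. We have shown that
\begin{equation}\label{eq:first}
0\simeq[r,w,r]_a+c^2[r,r,r]_a-[p,p,r]_a+[r,F,r]_b-[r,p,p]_{D_2k}+\mathcal M .
\end{equation}

We next transform the three terms with kernel $a$. For $v=r$ or $v=p$, shift the $(x,z)$ term of $[v,v,r]_a$ by $-x$. Since $\wedge$ is antisymmetric and $a$ is even in $x$, this replaces the kernel by $-a(x,z-x)$. Averaging the two expressions gives $[v,v,r]_a\simeq[v,v,r]_{\tilde a}$. In $[r,w,r]_a$ we insert the given decomposition of $w$ and use $\cL[r,g,r]_a\simeq0$, which yields
\[
[r,w,r]_a\simeq[r,e,r]_a+[p,g,r]_{D_1a}+[r,g,p]_{D_2a}+[r,h,r]_{D_3a}.
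\]
So \eqref{eq:first} becomes
\begin{equation}\label{eq:identity}
\begin{split}
0\simeq{}&[r,e,r]_a+[r,F,r]_b+c^2[r,r,r]_{\tilde a}-[p,p,r]_{\tilde a}-[r,p,p]_{D_2k}\\
&+[p,g,r]_{D_1a}+[r,g,p]_{D_2a}+[r,h,r]_{D_3a}+\mathcal M .
\end{split}
\end{equation}

\smallskip
\emph{Step 3: the contractions.} We split each bracket into its Wick part and its contractions. Functions of different types are uncorrelated. The contractions of $[f,f',f'']_a$ are therefore equivalent to
\[
\Big(\sum_{x,z}a(x,z)\big\langle(f_x)^1(f''_z)^1\big\rangle\Big)(f'_0)^2-\Big(\sum_{x,z}a(x,z)\big\langle(f'_0)^1(f''_z)^1\big\rangle\Big)(f_0)^2,
\]
where the superscripts are coordinates. For the brackets in the second line of \eqref{eq:identity}, both coefficients are $O(K^{-1/2})$, by \eqref{eq:second} and the decay of correlations. In the first line, recall that $r$ and $p$ are independent, that $e^2\simeq w_0^2$ and that $F=w+c^2r$. The contractions of that line thus add up to a function equivalent to $\Gamma_Kw_0^2+\Gamma'_Kr_0^2$, where $\Gamma'_K$ is some real number and
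\[
\Gamma_K=\sum_{x,z}(a+b)(x,z)\,\langle r_x^1r_z^1\rangle .
\]
The covariance depends only on $z-x$, and $D_3k$ sums to zero along each diagonal. So \eqref{eq:D3} gives
\[
\Gamma_K=2\sum_z\kappa(\tfrac12,z)\,\langle r_0^1r_z^1\rangle\longrightarrow2\chi>0 .
\]

Let $e'$ be the sum of all the Wick parts, of $\mathcal M$, and of the two-term expressions above for the brackets in the second line. We have $0\simeq\Gamma_Kw_0^2+\Gamma'_Kr_0^2+e'$. By Lemma \ref{lem:cubic}, \eqref{eq:kernels} and \eqref{eq:second},
\[
\|e'\|_{\cH}^2\le\frac{C(\lambda+\delta^2/\lambda)}{\log K}+O(K^{-1/2}).
\]
Since $w_0^2$ is orthogonal to $r_0^2$, \eqref{eq:orth} shows that $-\Gamma_K'r_0^2$ is the orthogonal projection of $e'$ on $r_0^2$. Hence $e_K=-(e'+\Gamma'_Kr_0^2)/\Gamma_K$ satisfies $w_0^2\simeq e_K$ and $\|e_K\|_{\cH}\le\|e'\|_{\cH}/\Gamma_K$. This proves (b).

All the functions used are of type $2$. Every sum above has $O(K^2)$ terms with bounded coefficients, and each term is a product of at most three translates of fixed local functions. All translations are by $O(K)$ sites, and shifting one term adds $O(K)$ terms to $h_K$. This proves (a).
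\end{proof}

\begin{corollary}\label{cor:decomp}
For every $\delta>0$ and $j\le d$ there are decompositions \eqref{eq:decomp} of type $j$ which satisfy \textup{(a)} and $\limsup_K\|e_K\|_{\cH}^2\log K\le\delta$.
\end{corollary}

\begin{proof}
Let $\lambda=\min(1,\delta/(2C_1))$. First apply Lemma \ref{lem:step} with $g=h=0$, $e=w_0$ and the parameter $1$. Fixing $K$ large, we obtain decompositions with $\|e^j\|_{\cH}\le\lambda$. Then apply the lemma to these decompositions, with the parameter $\lambda$.
\end{proof}

\subsection{Moderate deviations of the remainder}
From now on $K=\lfloor N^{1/40}\rfloor$.

\begin{lemma}\label{lem:deviation}
Let $\varepsilon,A'>0$. If $\delta$ in Corollary \ref{cor:decomp} is small enough, then for large $N$
\[
\mu_T(\Psi>\varepsilon)\le N^{-A'},\qquad\text{where}\quad\Psi=\frac1{\sqrt N}\max_{1\le y\le y'\le J}\Big|\sum_{x=y}^{y'}\tau_xe_K\Big| .
\]
\end{lemma}

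\begin{proof}
By a union bound it suffices to treat one pair $(y,y')$, with $A'+3$ in place of $A'$. Cut $[y,y']$ into blocks of length $\ell=\lfloor N^{1/4}\rfloor$ and one shorter block. Each block sum has $L^q$ norm at most $C_q\ell K^3\le C_qN^{13/40}$. So all block sums are bounded by $N^{2/5}$, outside an event whose probability is smaller than any power of $N$. We may thus discard the shorter block, and replace any other block sum by zero when it exceeds $N^{2/5}$ in absolute value. The truncated sums are centered, since $e_K$ is odd.

By (a) and \eqref{eq:mixing}, the variance of a block sum is at most
\[
\ell\,\|e_K\|_{\cH}^2+\sum_x|x|\,|\langle e_K\,\tau_xe_K\rangle|\le\ell\,\|e_K\|_{\cH}^2+C_\delta K^8\le\frac{50\,\delta\,\ell}{\log N}
\]
for large $N$. The even-numbered block sums depend on sets of sites at mutual distance at least $\ell/2$. By \eqref{eq:mixing}, their joint law is at most twice the product of their marginals. The same holds for the odd-numbered ones. Bernstein's inequality bounds the probability that one of these two totals exceeds $\varepsilon\sqrt N/3$ in absolute value by
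\[
8\exp\Big(-\frac{\varepsilon^2N}{C(\delta N/\log N+\varepsilon N^{9/10})}\Big),
\]
where $C$ does not depend on $\delta$. For $\delta$ small and $N$ large this is less than $N^{-A'-4}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:BG}}\label{sec:proofBG}
Fix a chain, a coordinate $j$ and $\varepsilon>0$, and put $\vartheta=\theta\wedge\zeta_A$. By Lemma \ref{lem:compare},
\begin{equation}\label{eq:domination}
\EE\big[\Phi(s)\one\{s\le\vartheta\}\big]\le CN^A\nu(\Phi),\qquad\Phi\ge0 .
\end{equation}
By Lemma \ref{lem:gibbs}, the law of the chain under $\nu$ is at most $C\mu_T$.

Consider a family of $O(N)$ observables $f$ with $\|f\|_{L^q(\nu)}\le C_q$ for all $q$. Applying \eqref{eq:domination} to $\sum_f|f|^q$ with $q$ large, we find that
\begin{equation}\label{eq:max}
\int_0^\vartheta\max_f|f(s)|\,ds\le N^{1/10}\qquad\text{with high probability.}
\end{equation}
The same bound holds for $\max_f|f(0)|$. So the terms with $\Theta$ in Lemma \ref{lem:force} are negligible.

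Take the decomposition given by Lemma \ref{lem:deviation} with $A'=2A+4$. Choose $x_0=O(K)$ such that, for $x_0<x\le J$, all the functions in \eqref{eq:decomp}, shifted by $x$, are supported at distance more than $R+1$ from both ends of the chain. By \eqref{eq:max}, the sites $x\le x_0$ contribute $O(KN^{1/10-1/2})$ to the bound of Lemma \ref{lem:force}. For the other sites, the time derivative of $\tau_xg_K$ under \eqref{eq:motion} is $\tau_x\cL g_K$, so
\begin{equation}\label{eq:along}
w_x^j(s)=\frac1N\frac d{ds}\tau_xg_K(s)+\tau_{x+1}h_K(s)-\tau_xh_K(s)+\tau_xe_K(s).
\end{equation}
We must sum this over $x_0<x<cN(t-s)$, integrate over $s\in[0,t]$ and divide by $\sqrt N$. The following three bounds hold with high probability, uniformly in $t\le\vartheta$.

For the first term we integrate in $s$ at fixed $x$. We have
\[
\sup_{s\le\vartheta}|\tau_xg_K(s)|^q\le|\tau_xg_K(0)|^q+qN\int_0^\vartheta|\tau_xg_K|^{q-1}|\tau_x\cL g_K|\,ds,
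\]
and by \eqref{eq:domination} the right side has expectation at most $C_qN^{A+1}K^{3q}$. Taking $q$ large gives $\max_x\sup_{s\le\vartheta}|\tau_xg_K(s)|\le N^{1/10}K^3$. As there are $O(N)$ sites, the first term contributes $O(K^3N^{1/10-1/2})=o(1)$.

The terms with $h_K$ telescope in $x$. By \eqref{eq:max} they also contribute $O(K^3N^{1/10-1/2})$.

The last term of \eqref{eq:along} contributes at most $\varepsilon t_*+\int_0^\vartheta\Psi\one\{\Psi>\varepsilon\}\,ds$. Since $\|\Psi\|_{L^2(\nu)}\le CN$, the integral has expectation at most $CN^{A+1-A'/2}=C/N$. As $\varepsilon$ is arbitrary, the proposition follows from Lemma \ref{lem:force}. \qed

\section{The heat exchanged by the reservoirs}\label{sec:heat}

In this section we assume (H3) and prove Proposition \ref{prop:heat}. The power $\dot H_\alpha$ is of order $N^{-1/2}$, so a direct estimate of the heat would be of order $\sqrt N$. We improve on this by subtracting a time derivative.

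\subsection{A corrector for the energy current}
Fix $\alpha\in\cA_i$ and $\varepsilon\in(0,1)$. Let $\ell=\lceil\varepsilon N\rceil$ and, for integers $x,y\ge0$ not both zero,
\[
\varphi_x=(1-x/\ell)_+,\qquad\psi(x,y)=\varphi_x\varphi_y\,\frac{x}{x+y}.
\]
Note that $\psi(0,y)=0$ and $\psi(x,0)=\varphi_x$. With sums over $x,y\ge1$ and $\beta\in\cA_i$, define
\begin{align*}
\Pi&=\sum_x\varphi_xp_x^\alpha,\qquad G=\Pi\cdot P_i+\sum_{\beta,x,y}\psi(x,y)\,p_x^\alpha\cdot p_y^\beta,\\
E&=\sum_x(\varphi_x-\varphi_{x-1})F_x^\alpha\cdot P_i+\sum_{\beta,x,y}\big(\psi(x,y)-\psi(x-1,y)\big)F_x^\alpha\cdot p_y^\beta\\
&\qquad+\sum_{\beta,x,y}\big(\psi(x,y)-\psi(x,y-1)\big)p_x^\alpha\cdot F_y^\beta .
\end{align*}
We compute $\dot G$ from \eqref{eq:motion} and \eqref{eq:parts}. The terms $\Pi\cdot F_1^\beta$ coming from $\dot P_i$ cancel the boundary terms at $y=0$, and what remains is
\[
\dot G=-P_i\cdot F_1^\alpha-E-N^{-1/2}\,\Pi\cdot\nabla_iU(X).
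\]
Since $m_iN\dot H_\alpha=-P_i\cdot F_1^\alpha$, we get
\begin{equation}\label{eq:heat}
m_i\big(H_\alpha(t)-H_\alpha(s)\big)=\frac{G(t)-G(s)}N+\int_s^t\Big(E+\frac{\Pi}{\sqrt N}\cdot\nabla_iU(X)\Big)ds' .
\end{equation}

\begin{lemma}\label{lem:tails}
For $N$ large and $u\ge\log N$,
\[
\nu\big(|G|>C\sqrt\varepsilon Nu\big)+\nu\big((|E|-C_\varepsilon u)_+\big)+\nu\big((N^{-1/2}|\Pi|-C\sqrt u)_+\big)\le C_\varepsilon e^{-u},
\]
where $C$ does not depend on $\varepsilon$.
\end{lemma}

\begin{proof}
Under $\nu$, the variables $P_i/\sqrt N$ and $p_x^\beta/\sqrt{T_\beta}$ form a standard Gaussian vector $\xi$, independent of the vector $F$ of all the stresses. The bound on $\Pi$ is a Gaussian tail bound. The function $G$ is a quadratic form in $\xi$ whose trace and Hilbert--Schmidt norm are at most $C(\ell+\sqrt{\ell N})\le C\sqrt\varepsilon N$. Diagonalizing it gives $\nu(e^{|G|/(C\sqrt\varepsilon N)})\le C$, and hence the bound on $G$.

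By (H1) and (H3), $H(r-v,p)\le H(r,p)-\sum_xv_x\cdot F_x+C\sum_x|v_x|^2$ for every deterministic $v$. Exponentiating and using the translation invariance of Lebesgue measure, we obtain
\[
\nu\big(e^{v\cdot F}\big)\le e^{C|v|^2}\qquad\text{for all }v .
\]
Write $E=F\cdot\mathsf K\xi$ for a matrix $\mathsf K$. The differences of $\psi$ that occur in $E$ vanish unless $x,y\le\ell$, and they are bounded by $3/(x+y)$. The first sum in $E$ corresponds to a block of Hilbert--Schmidt norm at most $C\sqrt{N/\ell}$. Hence $\|\mathsf K\|^2_{\mathrm{HS}}\le C_\varepsilon\log N$, and Hilbert's inequality gives $\|\mathsf K\|\le C_\varepsilon$ for the operator norm. For a sufficiently small $\lambda>0$, depending on $\varepsilon$ but not on $N$,
\[
\nu\big(e^{\pm\lambda E}\big)\le\nu\big(e^{C\lambda^2|\mathsf K\xi|^2}\big)\le e^{2C\lambda^2\|\mathsf K\|_{\mathrm{HS}}^2}\le N .
\]
We conclude with the inequality $(|E|-2u/\lambda)_+\le\lambda^{-1}e^{\lambda|E|-2u}$.
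\end{proof}

\subsection{Proof of Proposition \ref{prop:heat}}
Let $D(t)=\sum_\alpha|H_\alpha(t)-H_\alpha(0)|$. Conservation of the total energy gives $S\le C+C_0D$ for some constant $C_0$. For $A\ge1$, let $\eta_A=\inf\{t:D(t)\ge A\log N\}$ and $\vartheta=\theta\wedge\eta_A$. By Lemma \ref{lem:compare}, the law at time $s$, restricted to $\{s\le\vartheta\}$, is at most $CN^{C_0A}\nu$.

Apply Lemma \ref{lem:tails} with $u=(C_0+2)A\log N$, so that $N^{C_0A}e^{-u}\le N^{-2}$. With high probability, the following hold for each chain:
\begin{itemize}
\item $|G(s)|\le C\sqrt\varepsilon Nu$ at all the times $s\le\vartheta$ of the grid $N^{-1}\ZZ$;
\item the integrals over $[0,\vartheta]$ of $(|E|-C_\varepsilon u)_+$ and $(N^{-1/2}|\Pi|-C\sqrt u)_+$ are at most $1$;
\item $N\int_0^\vartheta|p_0|^q|F_1|^q\,ds\le1$, for a fixed $q>2C_0A+2$.
\end{itemize}
Indeed, the last quantity has expectation at most $C_qN^{1+C_0A-q/2}$. By H\"older's inequality and \eqref{eq:parts}, the third property implies that $H_\alpha$ changes by at most $1$ on any subinterval of $[0,\vartheta]$ of length at most $1/N$. Using \eqref{eq:heat} between grid points, we conclude that with high probability
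\[
|D(t)-D(s)|\le\big(C\sqrt\varepsilon+C_\varepsilon(t-s)\big)A\log N+o(\log N)\qquad\text{for all }s\le t\le\vartheta .
\]
Here $C$ and $C_\varepsilon$ do not depend on $A$. Choose $\varepsilon$, and then $h>0$, so that $C\sqrt\varepsilon+C_\varepsilon h\le1/3$. For each fixed $A\ge2$, it follows that with high probability
\[
\eta_A\le\theta\quad\Longrightarrow\quad\eta_A-\eta_{A/2}>h .
\]
Take an integer $l$ with $lh>t_*$, and use this for $A=2,4,\dots,2^l$. We find that $\eta_{2^l}>\theta$ with high probability. On that event $S\le C+C_02^l\log N$ on $[0,\theta]$, which proves the proposition. \qed

\section{Tightness}\label{sec:tight}

We finally prove Proposition \ref{prop:tight}. By \eqref{eq:Sbounded} and Lemma \ref{lem:compare}, the law at time $s$, restricted to $\{s\le\sigma\}$, is at most $C\nu$.

Fix $0\le s<t\le t_*$. Let $\ell=\lceil N(t-s)\rceil$ and $\Pi^\alpha=\sum_{x\ge1}(1-x/\ell)_+\,p_x^\alpha$. By \eqref{eq:motion} and \eqref{eq:parts},
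\[
\dot P_i+\sum_{\alpha\in\cA_i}\dot\Pi^\alpha=-\frac{\nabla_iU(X)}{\sqrt N}+\frac1\ell\sum_{\alpha\in\cA_i}\sum_{x=1}^\ell F_x^\alpha .
\]
Under $\nu$, the Gaussian vector $\Pi^\alpha$ has $L^4$ norm at most $C\sqrt{\ell-1}$. By Lemma \ref{lem:gibbs} and the summability of cumulants, $\sum_{x\le\ell}F_x^\alpha$ has $L^4$ norm at most $C\sqrt\ell$. Minkowski's inequality therefore gives
\[
\EE\big[|Y(t)-Y(s)|^4\one\{t\le\sigma\}\big]^{1/4}\le\frac C{\sqrt N}\Big(\sqrt{\ell-1}+\frac{N(t-s)}{\sqrt\ell}\Big)+C(t-s)\le C\sqrt{t-s}.
\]

Let $Z_l$ be the largest increment of $Y$, in norm, over the dyadic intervals of length $2^{-l}t_*$ that are contained in $[0,\sigma]$, with $Z_l=0$ if there is none. The last bound gives $\EE Z_l^4\le C2^{-l}$. Up to its endpoints, any subinterval of $[0,\sigma]$ of length at most $h$ is a non-overlapping union of such dyadic intervals, with at most two of each length. Since $Y$ is continuous, the supremum in Proposition \ref{prop:tight} is at most $2\sum_{l:\,2^{-l}t_*\le h}Z_l$. The expectation of this sum is at most $Ch^{1/4}$. \qed

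\begin{thebibliography}{99}

\bibitem{AN} A. Aggarwal and M. Nicoletti, Fluctuations for the Toda lattice, arXiv:2604.14346.

\bibitem{ABGS} R. Ahmed, C. Bernardin, P. Gon\c calves and M. Simon, A microscopic derivation of coupled SPDE's with a KPZ flavor, arXiv preprint (2019).

\bibitem{Bil} P. Billingsley, \emph{Convergence of Probability Measures}, Wiley, 1968.

\bibitem{BGS} T. Bodineau, I. Gallagher and L. Saint-Raymond, Derivation of an Ornstein--Uhlenbeck process for a massive particle in a rarified gas of particles, \emph{Ann. Henri Poincar\'e} 19 (2018); arXiv:1710.01610.

\bibitem{BLB} T. Bodineau and P. Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.

\bibitem{CD} N. Chernov and D. Dolgopyat, Brownian Brownian motion I, \emph{Mem. Amer. Math. Soc.} 198 (2009).

\bibitem{CLS} N. Chernov, J. L. Lebowitz and Ya. Sinai, Dynamics of a massive piston in an ideal gas, \emph{Russian Math. Surveys} 57 (2002); arXiv:cond-mat/0301163.

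\bibitem{Deu} J. M. Deutsch, Polymers in a vacuum, arXiv:0706.2001.

\bibitem{Doy} B. Doyon, Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems, \emph{Comm. Math. Phys.} 391 (2022); arXiv:2011.00611.

\bibitem{DGL} D. D\"urr, S. Goldstein and J. L. Lebowitz, A mechanical model of Brownian motion, \emph{Comm. Math. Phys.} 78 (1981), 507--530.

\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet and L. Rey-Bellet, Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures, \emph{Comm. Math. Phys.} 201 (1999), 657--697.

\bibitem{FKM} G. W. Ford, M. Kac and P. Mazur, Statistical mechanics of assemblies of coupled oscillators, \emph{J. Math. Phys.} 6 (1965), 504--515.

\bibitem{Geo} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.

\bibitem{GP} Ch. Gruber and J. Piasecki, Stationary motion of the adiabatic piston, \emph{Physica A} 268 (1999), 412--423.

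\bibitem{Hol} R. Holley, The motion of a heavy particle in an infinite one dimensional gas of hard spheres, \emph{Z. Wahrsch. Verw. Gebiete} 17 (1971), 181--219.

\bibitem{JP} V. Jak\v si\'c and C.-A. Pillet, Ergodic properties of classical dissipative systems I, \emph{Acta Math.} 181 (1998), 245--282.

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{MB} P. Mazur and E. Braun, On the statistical mechanical theory of Brownian motion, \emph{Physica} 30 (1964), 1973--1988.

\bibitem{OX} S. Olla and L. Xu, Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit, \emph{Nonlinearity} 33 (2020); arXiv:1808.00306.

\bibitem{Pfi} C.-E. Pfister, On the symmetry of the Gibbs states in two dimensional lattice systems, \emph{Comm. Math. Phys.} 79 (1981), 181--188.

\bibitem{RB} M. Romero-Bastida and E. Braun, Microscopic chaos from Brownian motion in a one-dimensional anharmonic oscillator chain, arXiv:nlin/0201059.

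\bibitem{Rub} R. J. Rubin, Statistical dynamics of simple cubic lattices. Model for the study of Brownian motion, \emph{J. Math. Phys.} 1 (1960), 309--318.

\bibitem{Spo} H. Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.

\bibitem{Tar} L. Tartar, Compensated compactness and applications to partial differential equations, in \emph{Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV}, Pitman, 1979.

\bibitem{Zam} A. B. Zamolodchikov, Expectation value of composite field $T\bar T$ in two-dimensional quantum field theory, arXiv:hep-th/0401146.

\end{thebibliography}

\end{document}
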